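\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\coh}{H}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\bx}{\mathbin{\square}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\newtheorem{thm}{Theorem}[section]
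\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Pointed Hopf algebras over arbitrary groups]
{Cohomology of finite dimensional pointed Hopf algebras over arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite dimensional pointed Hopf algebra over a field of characteristic $0$ has finitely generated cohomology, with no hypothesis on its group of grouplike elements. The same holds whenever the coradical is a subalgebra, and for the duals and Drinfeld doubles of such Hopf algebras. The proof uses Hodge theory on configuration spaces and no classification.

We also show that the cohomology of these doubles vanishes in odd degrees. It follows that a finite dimensional pointed Hopf algebra in characteristic $0$ is generated by grouplike and skew-primitive elements, as Andruskiewitsch and Schneider conjectured.
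\end{abstract}

\maketitle

\section{Introduction}

A finite dimensional Hopf algebra $H$ over a field $k$ has \emph{finitely generated cohomology} if the algebra $\coh^*(H,k)$ is finitely generated and $\coh^*(H,M)$ is a finitely generated module over it for each finite dimensional $H$-module $M$. Group algebras have this property by the classical work of Golod, Venkov and Evens. So do cocommutative Hopf algebras, by Friedlander and Suslin \cite{FS}, and the small quantum groups studied by Ginzburg and Kumar \cite{GK}. Etingof and Ostrik \cite{EO} conjectured it for all finite tensor categories. Later cases include doubles of finite group schemes \cite{Ne} and split abelian extensions \cite{AN}.

For pointed Hopf algebras in characteristic $0$, Mastnak, Pevtsova, Schauenburg and Witherspoon \cite{MPSW} proved the conjecture when the group of grouplike elements is abelian of order prime to $210$. Andruskiewitsch, Angiono, Pevtsova and Witherspoon \cite{AAPW} treated all abelian groups by going through the list of Nichols algebras of diagonal type, with some discrete families deferred to a sequel. Li and Liu \cite{LL} extended this to coradically graded pointed tensor categories over abelian groups. For braidings that are not diagonal much less is known. The main example is the Fomin--Kirillov algebra of dimension $12$, treated by \c Stefan and Vay \cite{SV}.

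Here we remove all hypotheses on the group. We prove that \emph{if $k$ has characteristic $0$ and the coradical of $H$ or of $H^*$ is a subalgebra, then $H$ and its Drinfeld double $D(H)$ have finitely generated cohomology, and $\coh^*(D(H),k)$ is concentrated in even degrees} (Theorem \ref{main}). This covers every finite dimensional pointed Hopf algebra over $k$.

The vanishing in degree $3$ has a structural consequence: a finite dimensional pointed Hopf algebra in characteristic $0$ is generated by its grouplike and skew-primitive elements (Corollary \ref{AS}). This was conjectured by Andruskiewitsch and Schneider \cite{AS}. It was proved for abelian groups by Angiono \cite{An}, and for particular nonabelian cases in a number of papers, recently in \cite{AnG}.

We do not prove the full conjecture of Etingof and Ostrik. Our method needs a semisimple Hopf algebra to start from, and it says nothing about a general $H$ for which neither coradical is a subalgebra. In characteristic $p$ we obtain only the case where $p$ is large compared with $\dim H$ (Corollary \ref{largep}).

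The essential case is that of a bosonization $R\# K$ of a Nichols algebra. In Section \ref{sheaves} we attach perverse sheaves on symmetric powers of $\C$ to modules over its double. Such sheaves go back to Bezrukavnikov, Finkelberg and Schechtman \cite{BFS}. Our construction is that of Kapranov and Schechtman \cite{KS} with marked points added, an extension which they proposed. Weights on Hurwitz spaces have also been related to shuffle algebras by Ma \cite{Ma}. In Section \ref{purity} we deduce two algebraic statements from Hodge theory. The first says that the cohomology of $R$ is generated from degree $0$ by extensions between simple modules of the double. The second says that certain nonsplit maps act as zero on it. In Section \ref{nichols} these make the cohomology a quotient of a module of covariants, which is finitely generated by Hilbert's argument. Section \ref{pointed} reaches the general case by degeneration.

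\section{Definitions and preliminary results}\label{prelim}

Until Section \ref{pointed} the ground field is $\C$.

\subsection*{Hopf bimodules}
Let $K$ be a semisimple Hopf algebra, and let $\cD$ be the category of finite dimensional Yetter--Drinfeld modules over $K$, with braiding $c$. It is the module category of the semisimple algebra $D(K)$. Let $0\ne V\in\cD$ have a finite dimensional Nichols algebra
\[R=\mathcal B(V)=R_0\oplus\dots\oplus R_\tau,\qquad R_\tau\neq0 .\]
Thus $R_1=V$ generates $R$ and is its space of primitive elements. The dual $R^*$ is again a Nichols algebra. By Poincar\'e duality \cite{AG}, $R_\tau$ is one dimensional, and the component in $V\ot R_{\tau-1}$ of the coproduct of a basis vector has the form
\begin{equation}\label{omega}
\omega=\textstyle\sum_a v_a\ot r_a,\quad\text{with $(v_a)$, $(r_a)$ bases of $V$, $R_{\tau-1}$.}
\end{equation}

Let $\cC$ be the category of Hopf bimodules over $R$ in $\cD$. It is monoidal under the cotensor product $\bx$ over $R$, with unit $\one=R$. We use the following facts from \cite{Be,BD}. A Hopf bimodule is free and cofree on each side. The product $\ot_R$ gives an equivalent monoidal structure. Taking coinvariants on one side is a monoidal equivalence with Yetter--Drinfeld modules over $R$ in $\cD$, and hence with $D(R\#K)$-modules. In particular $\cC$ is rigid and braided, and we write $c$ for its braiding too. The algebra
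\[A=\Ext^*_\cC(\one,\one)=\coh^*(D(R\#K),\C)\]
acts through $\bx$ on all $\Ext$ groups in $\cC$. The action commutes with Yoneda products up to the usual sign.

For $M\in\cC$, the space $\bigoplus_{p,q}(R^+)^{\ot p}\ot M\ot(R^+)^{\ot q}$ has a cobar differential, built from the coactions, and a bar differential, built from the actions. Denote the resulting cohomology and homology by $h^*(M)$ and $h_*(M)$. Then $h^0(M)$ is the space of two-sided coinvariants and $h_0(M)=M/(R^+M+MR^+)$. Both are nonzero if $M\neq0$. Also $h^*(\one)=\Cotor_R^*(\C,\C)$ and $h_*(\one)=\Tor^R_*(\C,\C)$.

The forgetful functor from $\cC$ to bicomodules has an exact left adjoint $\Delta$, and the forgetful functor to bimodules has an exact right adjoint $\nabla$. Both send $Y$ to $R\ot Y\ot R$. Applying them to $\lambda\in\cD$ with trivial structure gives objects $\Delta_\lambda,\nabla_\lambda$ such that
\begin{equation}\label{adj}
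\begin{split}
\Ext^i(\Delta_\lambda,M)&=\Hom_\cD(\lambda,h^i(M)),\\
\Ext^i(M,\nabla_\lambda)&=\Hom_\cD(h_i(M),\lambda).
\end{split}
\end{equation}
In particular $\Ext^*(\Delta_\lambda,\nabla_\mu)=\Hom_\cD(\lambda,\mu)$, in degree $0$. Factor the canonical map through its image:
\[\Delta_\lambda\xrightarrow{\ \pi_\lambda\ }L_\lambda\xrightarrow{\ \iota_\lambda\ }\nabla_\lambda .\]
Then $h^0(L_\lambda)=h_0(L_\lambda)=\lambda$. If $\lambda$ is simple, every nonzero subobject of $\nabla_\lambda$ contains $\lambda$, so $L_\lambda$ is the only simple subobject. Every simple object of $\cC$ maps nontrivially to such a $\nabla_\lambda$, and hence is one of these $L_\lambda$.

The category $\cC$ is the module category of a finite dimensional graded algebra, whose graded modules are the graded Hopf bimodules. For these we write $M\langle d\rangle_n=M_{n-d}$, and we denote extension groups in the graded category by $\ext$. Thus $\Ext^i(M,N)=\bigoplus_d\ext^i(M,N\langle d\rangle)$. The objects $\Delta_\lambda,L_\lambda,\nabla_\lambda$ are graded once $\lambda$ is assigned a degree, which is $0$ unless we say otherwise.

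Linear duality takes Hopf bimodules over $R$ to Hopf bimodules over $R^*$. It interchanges $\Delta$ with $\nabla$ and $\bx$ with $\ot_R$. So each statement proved for all $R$ about $\Ext^*(\Delta_\lambda,-)$ has a \emph{dual} about $\Ext^*(-,\nabla_\lambda)$.

\subsection*{Hodge modules}
We use Saito's mixed Hodge modules \cite{Sa1,Sa2,Sa3}. A pure Hodge module has a semisimple underlying perverse sheaf. The functors $i^!$ preserve lower bounds on weights, and $R\Gamma_c$ preserves upper bounds.

Let $i_0$ be the inclusion of the origin in $\C^m$. Call a constructible complex \emph{conic} if it is locally constant on the orbits of a linear $\C^\times$-action with positive weights. For such a complex, $i_0^!\to R\Gamma_c$ is an isomorphism. Consequently, for a conic Hodge module $\cP$,
\begin{equation}\label{pure}
\cP\text{ pure of weight }w\ \Longrightarrow\ \coh^i(i_0^!\cP)\text{ pure of weight }w+i .
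\end{equation}

\begin{thm}[Godfard \cite{Go1,Go2}]\label{godfard}
Let $Y_1,\dots,Y_n\in\cD$. The braiding defines a local system with fiber $Y_1\ot\cdots\ot Y_n$ on the space of $n$ distinct ordered points of $\C$. It is a direct summand of the complexification of a polarizable rational variation of Hodge structure on which all Dehn twists, including the full twist, have finite order.
\end{thm}

Tensoring summands with constant Hodge structures, we may take the variation to be of weight $0$. If $K=\C\Gamma$, the theorem is elementary: the braiding permutes tensors in the standard basis of $D(K)$, so the monodromy is finite. Thus our results on pointed Hopf algebras do not depend on \cite{Go1,Go2}.

Let $\cJ_e$ be the local system on $\C^\times$ with fiber $\C[s]/(s^e)$ and monodromy $\exp(s)$. The next theorem identifies the weight filtration with the Jantzen filtration.

\begin{thm}[{\cite[\S5.1]{BB}, \cite[\S3]{DV}}]\label{jantzen}
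Let $f$ be a regular function on a variety, let $j$ be the inclusion of $\{f\ne0\}$, and let $\cP$ be a pure Hodge module of weight $w$ on $\{f\neq0\}$. For $n\geq0$, identify the complex perverse sheaf $j_*\cP$ with $s^nj_*(\cP\ot f^*\cJ_{n+1})$. Then $W_{w+n}j_*\cP$ is its intersection with the image of $j_!(\cP\ot f^*\cJ_{n+1})$.
\end{thm}

The filtrations we use are defined functorially in terms of complex perverse sheaves, by Theorem \ref{jantzen} or as monodromy filtrations. Statements about them therefore pass to the direct summands in Theorem \ref{godfard}.

\begin{lemma}\label{hodge}
Let $\cP$ be a polarizable Hodge module of weight $w+1$ on $\C^m\times\C^\times$, conic for an action on $\C^m\times\C$. Suppose that its perverse nearby cycles $\Psi$ along the last coordinate have unipotent monodromy, with logarithm $N$.

{\rm(a)} The map $\coh^*(i_0^!W_w\Psi)\to\coh^*(i_0^!\Psi)$ is surjective.

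{\rm(b)} Let $u\colon\Psi\to\cT$ be a morphism of complex perverse sheaves with $\cT$ semisimple. If $uN=0$ and $u(W_w\Psi)=\cT$, then $u$ has a section.
\end{lemma}

\begin{proof}
Recall that $W$ is the monodromy filtration of $N$ centered at $w$.

(a) Let $i$ and $j$ be the inclusions of $\C^m\times 0$ and its complement. Apply $i_0^!$ to the triangle $i^!j_!\cP\to\Psi\xrightarrow{N}\Psi(-1)$. Since $j_!\cP$ is conic, the cokernel of
\[N\colon\coh^l(i_0^!\Psi)\to\coh^l(i_0^!\Psi)(-1)\]
embeds in $\coh_c^{l+1}(\C^m\times\C^\times,\cP)$, which has weights at most $w+l+2$. The top weight of the target survives in this cokernel. Hence $\coh^l(i_0^!\Psi)$ has weights at most $w+l$. It therefore maps to zero in $\coh^l(i_0^!(\Psi/W_w\Psi))$, whose weights exceed $w+l$.

(b) Let $S$ be the socle of the perverse sheaf $\ker N$, and put $G=\gr^W\ker N$. The space $\Hom(G,\ker N)$ of morphisms of perverse sheaves is a mixed Hodge structure, and evaluation $\Hom(G,\ker N)\ot G\to\ker N$ is a morphism of mixed Hodge modules by adjunction. Its image is $S$. So $S$ is a mixed Hodge submodule of $W_w\Psi$, and $\gr_w^WS$ is a Hodge submodule of the primitive part of $\gr_w^W\Psi$.

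A polarization of $\cP$ identifies $\Psi$ with its Verdier dual, up to a twist, and polarizes this primitive part \cite[\S5.2]{Sa1}. The dual of $S$ is then the largest semisimple quotient $Q$ of $\coker N$, which has weights at least $w$. A polarization is nondegenerate on every Hodge submodule, so $S\to\Psi\to Q$ induces an isomorphism $\gr_w^WS\to W_wQ$. Thus $S$ and $W_w\Psi$ have the same image in $Q$. Since $u$ factors through $Q$, we get $u(S)=\cT$. As $S$ is semisimple, $u$ has a section.
\end{proof}

\subsection*{A degeneration lemma}
Say that a finite dimensional Hopf algebra $H$ has \emph{property} (E) if $D(H)$ has finitely generated cohomology and $\coh^*(D(H),\C)$ is concentrated in even degrees.

\begin{lemma}\label{deform}
If $H$ has a finite Hopf algebra filtration for which $\gr H$ has property {\rm(E)}, then $H$ has property {\rm(E)}.
\end{lemma}

\begin{proof}
Give $H^*$ the dual filtration. The product of $D(H)=H^*\ot H$ is composed of structure maps and the evaluation pairing. So $D(H)$ has a finite filtration with $\gr D(H)=D(\gr H)$. The multiplicative spectral sequence of the filtered bar complex starts in even degrees and therefore degenerates. This gives $\gr\coh^*(D(H),\C)=\coh^*(D(\gr H),\C)$.

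Filter a finite dimensional module $M$ as a quotient of a free module. Its spectral sequence is a module over the degenerate one. Hence $\gr\coh^*(D(H),M)$ is a subquotient of the Noetherian module $\coh^*(D(\gr H),\gr M)$. All filtrations are finite in each degree, so generators lift.
\end{proof}

\section{Perverse sheaves attached to Hopf bimodules}\label{sheaves}

Fix real numbers $z_1<\dots<z_n$, the \emph{marked points}, and graded Hopf bimodules $M_1,\dots,M_n$ concentrated in nonnegative degrees. View $Z_m=\Sym^m\C\simeq\C^m$ as the space of effective divisors $D=\sum D(x)[x]$ of degree $m$. Call the unmarked points of a divisor \emph{free}. Stratify $Z_m$ by the multiplicities $D(z_i)$ and the multiset of multiplicities of the free points. In the following construction and in Proposition \ref{cousin}, we may replace $K$ by $K\ot\C\Z$.

We start on the real line. For a finite set $F\subset\R$ containing the marked points, let $M^F=\bigotimes_{x\in F}M_x$, where $M_{z_i}=M_i$ and $M_x=R$ for other $x$. This is a bimodule over the braided tensor product algebra $R^F=\bigotimes_{x\in F}R$, and it is graded by divisors supported on $F$. Define a sheaf $\cM$ on $\Sym^a\R$ whose stalk at $\delta$ is the component of $M^F$ of degree $\delta$. When points of $\delta$ split, the generalization maps are the iterated coproducts and coactions. Define $\cR$ in the same way without marked points. Since the coproduct and coactions are multiplicative, $\cR$ is an algebra, and $\cM$ is an $\cR$-bimodule, for convolution along addition of divisors.

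Now let $\mathbf a=(a_{-p},\dots,a_q)$ have sum $m$, with $a_0\geq0$ and all other $a_r>0$. Put
\[Y_{p,q}=\{y_{-p}\le\dots\le y_0=0\le\dots\le y_q\}\subset\R^{p+q}.\]
There is a finite map $\rho_{\mathbf a}\colon Y_{p,q}\times\prod_r\Sym^{a_r}\R\to Z_m$ which places the $r$th real divisor on the horizontal line of height $y_r$. We call these real divisors \emph{rows}. Set
\[\cF^{-l}=\bigoplus_{\mathbf a:\ p+q=l}\rho_{\mathbf a*}
\bigl(\C_{Y_{p,q}}\boxtimes\cR^{\boxtimes p}\boxtimes\cM\boxtimes\cR^{\boxtimes q}\bigr).\]
The differential is the alternating sum of the maps that restrict to a face $y_r=y_{r+1}$ and multiply the two rows. Denote this complex by $\cF_m(M_1,\dots,M_n)$. In $\cF_m(M)$ the marked point is always $0$.

\begin{prop}\label{cousin}
Let $\cF=\cF_m(M_1,\dots,M_n)$.

{\rm(a)} The costalk of $\cF$ at $D$ has cohomology
\[\bigotimes_{x\ \mathrm{free}}h^*(\one)_{D(x)}\ot\bigotimes_ih^*(M_i)_{D(z_i)}.\]
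The complex $i_0^!\cF_m(M)$ is, functorially in $M$, the degree $m$ part of the cobar complex of $M$.

{\rm(b)} A morphism in the derived category between two such complexes is given by a unique chain map.

{\rm(c)} The stalk of $\cF$ at $D$ has cohomology given by the formula in {\rm(a)}, with $h_l$ in degree $-l$ in place of $h^l$. The complex $\cF$ is perverse, is constructible for our stratification, and is exact in each $M_i$.

{\rm(d)} On the open stratum, $\cF=\cL[m]$. Here $\cL$ is the local system with fiber $V^{\ot m}\ot(M_1)_0\ot\cdots\ot(M_n)_0$ defined by the braiding, twisted by the sign character of $S_m$.

{\rm(e)} Let $j$ be the inclusion of the divisors avoiding the marked points. Then $j^*\cF$ is the intermediate extension of $\cL[m]$. If $M_i=L_{\lambda_i}$ for all $i$, so is $\cF$. Moreover $\cF_m(\Delta_\lambda)=j_!j^*\cF_m(\Delta_\lambda)$ and $\cF_m(\nabla_\lambda)=j_*j^*\cF_m(\nabla_\lambda)$.
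\end{prop}

\begin{proof}
Let $T_l\subset Z_m$ be the closed set of divisors with at most $l$ distinct nonzero heights. The sheaf $\cF^{-l}$ is supported on $T_l$. It has no local cohomology along $T_{l-1}$, because the constant sheaf on $Y_{p,q}$ has none along the boundary.

(a) If $D\in T_l\setminus T_{l-1}$, only $\cF^{-l}$ contributes to the costalk. There $D$ has a single preimage, which lies over the interior of $Y_{p,q}$. The factor $Y_{p,q}$ contributes degree $l$, cancelling the shift. The costalks of $\cR$ and $\cM$ are computed by compactly supported cellular cochains on the star of a cell. These form the tensor product of the cobar complexes at the points of $D$.

(b) For two such complexes, $R\Hom(\cF^{-l},\cF'^{-l'})=0$ when $l<l'$. In the spectral sequence of the stupid filtrations, the only terms of total degree at most $0$ are therefore the $\Hom(\cF^{-l},\cF'^{-l})$. The cycles among them are the chain maps.

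(c) The stalk at $D$ is a tensor product with one factor for each horizontal line. The factor is the component, in the multidegree given by $D$, of the normalized complex of $(R^F)^{\ot p}$ for a nonreal line, and of the bisimplicial object $(R^F)^{\ot p}\ot M^F\ot(R^F)^{\ot q}$ for the real line. As in \cite[\S3]{MPSW}, the braiding identifies these with the degreewise tensor products, over $x\in F$, of $R^{\ot p}$ and of $R^{\ot p}\ot M_x\ot R^{\ot q}$ respectively. If $M_x=R$, the counit gives quasi-isomorphisms from the latter to each of the bar constructions $R^{\ot p}$ and $R^{\ot q}$. The Eilenberg--Zilber theorem now gives the formula for the stalk.

Move the free points slightly, without splitting them, to distinct nonzero heights. The generalization map retains exactly the tensors in which every entry is concentrated at one free point or at the set of marked points, in the order of the new heights. Up to sign and an invertible braiding, this is the Alexander--Whitney map followed by the counit maps above, with the factors ordered by height and the marked points kept together. It is thus a quasi-isomorphism. By the two-out-of-three property, so is every generalization map within a stratum. This proves constructibility.

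A stratum with $k$ free points has dimension $k$. Along it the stalks lie in degrees $\leq-k$ and the costalks in degrees $\geq k$, so $\cF$ is perverse. Exactness holds term by term.

(d) Suppose that all points are simple and have distinct nonzero heights. The stalk is then the tensor product of the copies of $V$ and of $(M_1)_0\ot\dots\ot(M_n)_0$, ordered by height. On a wall where two free points have the same height, the corresponding factor is the complex
\[(1,c)\colon V^{\ot2}\oplus V^{\ot 2}\to V^{\ot2}.\]
So when the right-hand point rises past the left-hand one, the transition map is $-c$. The same computation applies when a point rises through the real axis. The transition map is then minus the braiding which uses $c$ for the marked points on its left and $c^{-1}$ for those on its right. A loop crosses the real axis an even number of times, and (d) follows.

(e) The spaces $h_1(\one)$ and $h^1(\one)$ lie in degree $1$, while $h_0(L_\lambda)$ and $h^0(L_\lambda)$ lie in degree $0$. This makes both inequalities in the proof of (c) strict on the relevant strata other than the open one. Finally, $h_*(\Delta_\lambda)=\lambda=h^*(\nabla_\lambda)$. So the stalks of $\cF_m(\Delta_\lambda)$ and the costalks of $\cF_m(\nabla_\lambda)$ vanish where $D(0)>0$.
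\end{proof}

Let $m=d+k$, and let $B_l$ be the open disc of radius $1/3$ about $l\sqrt{-1}$. On the open set $\Omega=\Sym^dB_0\times B_1\times\dots\times B_k\subset Z_m$, the definition gives an isomorphism, natural in $M$,
\begin{equation}\label{fact}
\cF_m(M)|_\Omega\simeq\cF_d(M)\boxtimes V^{\ot k}[k].
\end{equation}

Next we let the marked points collide. Let $L_1,\dots,L_n$ be simple objects of $\cC$, and let $e\geq1$. On $Z_m\times\C^\times$, place the marked points at $t^ez_i$, where $t$ is the last coordinate. Let $\cP_m$ be the intermediate extension of the local system described in Proposition \ref{cousin}(d) for $M_i=L_i$. Take $e$ so divisible that the $e$th power of the full twist acts trivially. Then $\cP_m$ is equivariant for the action $a\cdot(D,t)=(a^eD,at)$, where $a^eD$ denotes dilation of the plane. Its restriction to $t=1$ is $\cF_m(L_1,\dots,L_n)[1]$.

\begin{prop}\label{nearby}
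Let $X=L_1\bx\cdots\bx L_n$. The perverse nearby cycles of $\cP_m$ at $t=0$ are isomorphic to $\cF_m(X)$. For $M=X$, the isomorphism \eqref{fact} commutes with the monodromy.
\end{prop}

\begin{proof}
Repeat the construction over $t\in[0,\infty)$. For $t>0$ put $L_i$ at $t^ez_i$, and for $t=0$ put $X$ at $0$. The new generalization maps of $\cM$ are the inclusion $X\subset L_1\ot\dots\ot L_n$ followed by coactions. They are well defined by the definition of $\bx$, and they are multiplicative. We obtain a complex $\cG$ on $Z_m\times[0,\infty)$. It restricts to $\cF_m(X)$ at $t=0$ and to $\cP_m[-1]$ on $t>0$.

Compute its costalk at $(D,0)$ as in Proposition \ref{cousin}(a). The factor at the origin is, up to shift, a graded component of the cone of the inclusion of the cobar complex of $X$ into the cobar complex
\[\bigoplus(R^+)^{\ot p_0}\ot L_1\ot(R^+)^{\ot p_1}\ot\cdots\ot L_n\ot(R^+)^{\ot p_n}.\]
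This inclusion is a quasi-isomorphism, since Hopf bimodules are cofree on each side. So all costalks along $t=0$ vanish, and $\cG$ is the derived direct image of its restriction to $t>0$. By the Milnor fibration, nearby cycles can be computed along a ray. This proves the first statement.

Over $\Omega$ and for small complex $t$, the local system splits off the constant factor $V^{\ot k}$, so $\cP_m\simeq\cP_d\boxtimes V^{\ot k}[k]$. For $t>0$ this is the analog of \eqref{fact} for $\cG$, since the two isomorphisms agree on the open stratum. The second statement follows.
\end{proof}

The functor $\cF_m$ need not be full. The next lemma recovers the morphisms that we need, using the top component $R_\tau$.

\begin{lemma}\label{reflect}
Let $M$ be a graded Hopf bimodule in nonnegative degrees, let $d\geq0$, and let $\phi\colon M\to\one\langle d\rangle$ be a graded morphism. If $\cF_{d+\tau}(\phi)$ has a section, then so does $\phi$.
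\end{lemma}

\begin{proof}
By Proposition \ref{cousin}(b), the section is a chain map $\sigma$. Averaging with a separability idempotent of $D(K)$, we may assume it is $D(K)$-linear.

On the stalks of $\cF^0$ at $d[0]+\tau[1]$, it is a morphism $R_\tau\to M_d\ot R_\tau$ in $\cD$. As $R_\tau$ is invertible, this is $r\mapsto g\ot r$ for a $D(K)$-invariant vector $g\in M_d$, and $\phi(g)=1$. If points are split off from $0$, the stalk of the source becomes zero. Hence $g\in h^0(M)$. It suffices to prove that $vg=gv$ for all $v\in V$. Indeed, $V$ generates $R$, so $r\mapsto rg$ is then a map of Hopf bimodules and a section of $\phi$.

Consider the divisors $D_x=d[0]+[x]+(\tau-1)[1]$. For $0<x<1$, generalization gives $\sigma(1\ot\omega)=g\ot\omega$, with $\omega$ as in \eqref{omega}. For $x$ in the lower, respectively upper, half plane, the source has the following elements in degree $-1$:
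\[\omega^-=\textstyle\sum_av_a\ot(1\ot r_a),\qquad\omega^+=1\ot c^{-1}(\omega)\in(\C\ot R_{\tau-1})\ot V.\]
They extend to constant sections over the closed half planes, and so do their images under $\sigma$. Here we use that each summand of a stalk of $\cF^{-1}$ is detected by moving its extra row off the real axis.

For $0<x<1$, the differential is an invertible braiding on each of the two summands in question, and it takes $\omega^\pm$ to $1\ot\omega$. Since $g$ braids trivially with everything, it follows that
\[\sigma(\omega^-)=\textstyle\sum_av_a\ot(g\ot r_a),\qquad\sigma(\omega^+)=g\ot c^{-1}(\omega).\]
Now take $x=0$. Both $\omega^-$ and $\omega^+$ have differential $\sum v_a\ot r_a$. Their images have differentials $\sum v_ag\ot r_a$ and $\sum gv_a\ot r_a$, which must be equal. By \eqref{omega}, $vg=gv$ for all $v\in V$.
\end{proof}

\section{Two consequences of purity}\label{purity}

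\begin{thm}\label{linear}
Let $\lambda\in\cD$ be simple. Then $\nabla_\lambda$ has a finite increasing filtration by graded subobjects, with semisimple quotients $G_0=L_\lambda$, $G_1,G_2,\dots$, having the following property. For each simple $\mu\in\cD$ placed in any degree, the Yoneda products with the extension classes form a complex
\[\cdots\to\ext^{*-2}(\Delta_\mu,G_2)\to\ext^{*-1}(\Delta_\mu,G_1)\to\ext^*(\Delta_\mu,G_0)\to0,\]
whose homology is $\C\pi_\lambda$ if $\mu=\lambda$ and is zero otherwise.
\end{thm}

\begin{proof}
Regard $R$ as a Hopf algebra over $K\ot\C\Z$, with $\Z$ coacting by the grading and acting trivially. Put $\lambda_e=\lambda\ot\C[s]/(s^e)$, with $\Z$ coacting trivially and its generator acting by $\exp(s)$. Identify $\nabla_\lambda$ with $s^n\nabla_{\lambda_{n+1}}$, and let $J_n$ be its intersection with the image of $\Delta_{\lambda_{n+1}}$. These form an increasing filtration with $J_0=L_\lambda$. Put $G_n=J_n/J_{n-1}$.

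Let $f\colon Z_m\to\C$ be the product of the points, and let $\cP=j^*\cF_m(L_\lambda)$. By Proposition \ref{cousin}(d,e), the functor $\cF_m$ takes $\Delta_{\lambda_e}\to\nabla_{\lambda_e}$ to the canonical map
\[j_!(\cP\ot f^*\cJ_e)\to j_*(\cP\ot f^*\cJ_e).\]
By Theorem \ref{godfard}, pushed forward from ordered configurations, $\cP$ is a direct summand of a conic pure Hodge module of weight $m$. Since $\cF_m$ is exact, Theorem \ref{jantzen} shows that $\cF_m(J_n)$ is the corresponding summand of $W_{m+n}$. In particular $h^0(\nabla_\lambda/\bigcup J_n)=0$, so the filtration is exhaustive.

Each $\cF_m(G_n)$ is semisimple, so $\coh^0(i_0^!\cF_m(G_n))\to\coh^0(i_0^*\cF_m(G_n))$ is bijective. That is, the natural map from $Y=h^0(G_n)$ to $h_0(G_n)$ is bijective. Then $\Delta_Y\to G_n$ is surjective and $G_n\to\nabla_Y$ is injective. Hence $G_n=L_Y$ is semisimple.

Consider the spectral sequence of the filtration, with first page $h^*(G_n)_m=\coh^*(i_0^!\cF_m(G_n))$. It is a direct summand of a weight spectral sequence in which, by \eqref{pure}, the term containing $h^i(G_n)_m$ is pure of weight $m+n+i$. The differential $d_r$ changes $(i,n)$ to $(i+1,n-r)$, so it vanishes for $r\geq2$. The second page is therefore $h^*(\nabla_\lambda)=\lambda=h^0(G_0)$. Now apply \eqref{adj}.
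\end{proof}

Exactness at $G_0$ and induction on $i$ give the following.

\begin{cor}\label{generation}
For simple $\mu\in\cD$ and $L\in\cC$, the space $\Ext^i(\Delta_\mu,L)$ is spanned by products $x_1\cdots x_i\pi_\mu$, where each $x_l$ is a class in $\Ext^1$ between simple objects.
\end{cor}

\begin{thm}\label{vanishing}
Let $X$ be a $\bx$-product of simple objects of $\cC$. If $\phi\colon X\to\one$ has no section, then $h^*(\phi)=0$.
\end{thm}

\begin{proof}
A homogeneous section of a homogeneous component of $\phi$ would be a section of $\phi$, since the endomorphisms of $\one$ are scalars. So we may assume that $\phi$ is a nonzero graded map $X\to\one\langle d\rangle$.

Let $m\geq d$. Write $\Psi_m=\cF_m(X)$, $\cT_m=\cF_m(\one\langle d\rangle)$ and $u_m=\cF_m(\phi)$. The perverse sheaf $\cT_m$ is the direct image of $\cF_{m-d}(\one)$ under $D\mapsto D+d[0]$. It is thus the intermediate extension of a semisimple local system on a connected stratum, and this stratum meets $\Omega$.

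By Proposition \ref{nearby} and Theorem \ref{godfard}, for sufficiently divisible $e$ the sheaf $\Psi_m$ is a direct summand of nearby cycles as in Lemma \ref{hodge}. Let $\Psi_m'\subset\Psi_m$ be the middle step of the monodromy filtration, that is, the corresponding summand of $W_w$.

We have $u_mN=0$. Indeed, as $\cP_m$ is equivariant, the monodromy of $\Psi_m$ is inverse to transport along the loops $a\mapsto a^eD$, $|a|=1$ (see \cite{Ve}). This transport is a natural automorphism of conic perverse sheaves. On the quotient $\cT_m$ it is unipotent, and it is scalar on each simple summand, so it is the identity there.

By \eqref{fact} and Proposition \ref{nearby},
\[u_m(\Psi_m')|_\Omega=u_d(\Psi_d')\boxtimes V^{\ot(m-d)}[m-d].\]
A subobject of $\cT_m$ is determined by its restriction to $\Omega$, and $\cT_d$ is a one dimensional skyscraper. So either $u_m(\Psi_m')=\cT_m$ for all $m$, or $u_m(\Psi_m')=0$ for all $m$. In the first case $u_{d+\tau}$ has a section by Lemma \ref{hodge}(b), and then so does $\phi$ by Lemma \ref{reflect}. Hence the second case holds. By Lemma \ref{hodge}(a), $u_m$ induces zero on $\coh^*(i_0^!\Psi_m)=h^*(X)_m$.
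\end{proof}

\section{Bosonizations of Nichols algebras}\label{nichols}

From here on the argument is algebraic. For $f\in\Ext^*(X,X)$ put
\[\tr(f)=\mathrm{ev}\circ c\circ(f\bx1_{X^*})\circ\mathrm{coev}\in A.\]
Then $\tr(fg)=(-1)^{|f||g|}\tr(gf)$, and $\tr(f)=f$ when $X=\one$. A morphism $f\colon X\to Y$ is \emph{negligible} if $\tr(fg)=0$ for all morphisms $g\colon Y\to X$. In particular, a morphism to $\one$ is negligible exactly when it has no section. The negligible morphisms form a tensor ideal. Since nilpotent endomorphisms have trace zero, the quotient $\overline\cC$ is a semisimple rigid braided category. This is the usual semisimplification (see \cite{EO2}), with the braiding taking the place of a pivotal structure.

Let $\cS\subset\overline\cC$ be the full subcategory of objects whose double braiding with every object is trivial. It is a semisimple symmetric tensor category in which lengths of tensor powers grow at most exponentially. By Deligne's theorem \cite{De}, such a category has an exact faithful symmetric tensor functor to finite dimensional super vector spaces.

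\begin{lemma}\label{transparent}
If $L$ is simple and $\Ext^*(L,\one)\ne0$, then $\overline L\in\cS$.
\end{lemma}

\begin{proof}
Choose $0\neq x\in\Ext^i(L,\one)$ and $Y\in\cC$. Naturality of the braiding gives $(x\bx1_Y)(c^2-1)=0$. For any endomorphism $g$ of $L\bx Y$, the partial trace of $(c^2-1)g$ over $Y$ is therefore an endomorphism of $L$ annihilated by $x$. It is a scalar, so it is zero. The trace over $L\bx Y$ is the iterated partial trace after composing with a power of $c^2$. Hence $c^2-1$ is negligible.
\end{proof}

\begin{prop}\label{half}
There is a finitely generated graded subalgebra $A'\subset A$ over which $\Ext^*(\Delta_\lambda,M)$ and $\Ext^*(M,\nabla_\lambda)$ are finitely generated for all $\lambda\in\cD$ and $M\in\cC$.
\end{prop}

\begin{proof}
Let $U$ be the sum of the simple objects $L$ with $\Ext^*(L,\one)\neq0$, and let $x_1,\dots,x_b$ be a basis of $\Ext^1(U,U)$. By rigidity these classes combine to a class $\xi\in\Ext^1(\one,Y)$, where $Y=(U\bx U^*)^{\oplus b}$. For $v\in\Hom(\Delta_\lambda,U)$ define
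\begin{align*}
\alpha&\colon\textstyle\bigoplus_i\Hom(Y^{\bx i},\one)\to A,
&\psi&\mapsto\psi\circ\xi^{\bx i},\\
\beta_v&\colon\textstyle\bigoplus_i\Hom(Y^{\bx i}\bx U,\one)\to\Ext^*(\Delta_\lambda,\one),
&\phi&\mapsto\phi\circ(\xi^{\bx i}\bx1_U)\circ v.
\end{align*}
Then $\beta_v(\psi\bx\phi)=\pm\alpha(\psi)\beta_v(\phi)$.

A nonzero product in Corollary \ref{generation} with target $\one$ passes only through summands of $U$. So $\Ext^i(\Delta_\lambda,\one)$ is spanned by the classes $p\,x_{a_1}\cdots x_{a_i}v$, where $p\colon U\to\one$ is the projection. Each of these is $\beta_v(\phi)$ for a morphism $\phi$ composed of projections and evaluations. Thus the images of finitely many $\beta_v$ span $\Ext^*(\Delta_\lambda,\one)$.

The object $Y^{\bx i}\bx U$ is a direct sum of products of simple objects. By Theorem \ref{vanishing}, $\beta_v$ vanishes on negligible morphisms. By Lemma \ref{transparent}, $\overline Y$ and $\overline U$ lie in $\cS$. Since $c\circ(\xi\bx\xi)=-\xi\bx\xi$, the map $\beta_v$ factors through
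\[C=\Hom_\cS(\one,\overline U{}^*\ot\Lambda),\]
where $\Lambda$ is the exterior algebra of $\overline Y{}^*$ in $\cS$. This is a graded module over $B=\Hom_\cS(\one,\Lambda)$.

Deligne's functor takes $\Lambda$ to the tensor product of an exterior algebra and a polynomial algebra, each on finitely many generators. So $\Lambda$ and $\overline U{}^*\ot\Lambda$ are Noetherian $\Lambda$-modules. Because $\cS$ is semisimple, any graded submodule $I$ of $B$ or $C$ is recovered as $\Hom_\cS(\one,I\Lambda)$. Therefore $B$ is a finitely generated algebra and $C$ is a finitely generated $B$-module. Lift their generators to morphisms in $\cC$, and let $A'$ be generated by the images under $\alpha$ of the lifted generators of $B$. The product formula shows that $\Ext^*(\Delta_\lambda,\one)$ is finitely generated over $A'$. Being graded commutative, $A'$ is Noetherian.

The functor $M\mapsto M^{\operatorname{co}R}$ from $\cC$ to left $R$-comodules is monoidal. Its left adjoint is $\Delta$, applied with trivial right coaction. Rigidity gives $M\bx\Delta_\lambda\simeq\Delta(M^{\operatorname{co}R}\ot\lambda)$, which has a finite filtration with quotients $\Delta_\mu$. Hence $\Ext^*(\Delta_\lambda,M)\simeq\Ext^*(M^*\bx\Delta_\lambda,\one)$ is finitely generated over $A'$ for every $M$. Finally, enlarge $A'$ by the generators given by the dual statement.
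\end{proof}

To pass to all extensions in $\cC$, we use arguments from the theory of highest weight categories (compare \cite{CPS,ADL}). In graded statements below, $\mu$ ranges over the simple objects of $\cD$ placed in all degrees.

\begin{lemma}\label{KL}
Let $M,N$ be semisimple graded Hopf bimodules. Then $\ext^*(M,N)$ has a filtration, finite in each cohomological degree, with
\[\gr^n\ext^*(M,N)=\bigoplus_{\deg\mu=n}\ext^*(\Delta_\mu,N)\ot\ext^*(M,\nabla_\mu).\]
It is compatible with Yoneda products by classes between semisimple objects. For $w\in\ext^*(M,L_\mu)$ and $u\in\ext^*(L_\mu,N)$, the product $uw$ represents $u\pi_\mu\ot\iota_\mu w$.
\end{lemma}

\begin{proof}
Resolve $M$ by graded projectives of the form $\Delta(Y)$, and $N$ by graded injectives of the form $\nabla(Y)$. Their terms $P$ and $I$ have filtrations with quotients $\Delta_\mu$ and $\nabla_\mu$ respectively. Filter the graded maps $P\to I$ by the condition of vanishing in degrees less than $n$. Taking the component of degree $n$ embeds the $n$th quotient in
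\[\Hom_\cD(h_0(P)_n,h^0(I)_n)=\bigoplus_{\deg\mu=n}\ext^0(\Delta_\mu,I)\ot\ext^0(P,\nabla_\mu).\]
Since $\ext^*(\Delta_\mu,\nabla_\nu)=\delta_{\mu\nu}\C$, counting dimensions shows that these embeddings are bijective.

We obtain a spectral sequence converging to $\ext^*(M,N)$, natural for Yoneda products, whose first page is the right side of the asserted formula. For $M=N=L_\mu$, the element $\pi_\mu\ot\iota_\mu$ is a permanent cycle representing the identity. By naturality every $u\pi_\mu\ot\iota_\mu w$ is a permanent cycle. These span the first page by Corollary \ref{generation} and its dual.
\end{proof}

\begin{thm}\label{graded}
The Hopf algebra $R\#K$ has property {\rm(E)}.
\end{thm}

\begin{proof}
Let $L$ be the sum of the simple objects of $\cC$, and let $E=\Ext^*(L,L)$.

\emph{Finite generation.} Enlarge $A'$ so that it is graded by internal degree as well. By Proposition \ref{half}, Corollary \ref{generation} and its dual, for each simple $\lambda$ there are finitely many homogeneous classes $u_a\in\Ext^*(L_\lambda,L)$ and $w_b\in\Ext^*(L,L_\lambda)$ such that the $u_a\pi_\lambda$ generate $\Ext^*(\Delta_\lambda,L)$ and the $\iota_\lambda w_b$ generate $\Ext^*(L,\nabla_\lambda)$ over $A'$. By Lemma \ref{KL}, the spaces $(A'u_a)(A'w_b)=A'u_aw_b$ span $E$. So $E$ is a Noetherian $A'$-module, as is its summand $A$. Induction on length gives the same for every $\Ext^*(\one,M)$.

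\emph{The graded algebra $E$ has finite global dimension.} Bigraded $E$-modules are the graded modules over $\widetilde E=\bigoplus_{\mu,\nu}\ext^*(L_\mu,L_\nu)$. Consider the left and right $\widetilde E$-modules
\[N^+_\mu=\bigoplus_\nu\ext^*(\Delta_\mu,L_\nu),\qquad
N^-_\mu=\bigoplus_\nu\ext^*(L_\nu,\nabla_\mu).\]
With $G_n$ as in Theorem \ref{linear}, $\bigoplus_\nu\ext^*(L_\nu,G_\bullet)$ is a finite complex of projective right modules. By Lemma \ref{KL}, its associated graded complex is $\bigoplus_\mu\ext^*(\Delta_\mu,G_\bullet)\ot N_\mu^-$. By Theorem \ref{linear}, it is therefore a resolution of $N^-_\lambda$. There are finitely many $\lambda$ up to shift. Together with the dual statement, this bounds the projective dimensions of all $N_\mu^\pm$ by some $\ell$.

Lemma \ref{KL} filters the bimodule $\widetilde E$ with associated graded $\bigoplus_\mu N_\mu^+\ot N^-_\mu$. For simple graded right and left modules $S$ and $S'$, this filters $S\ot^{\mathbb L}_{\widetilde E}\widetilde E\ot^{\mathbb L}_{\widetilde E}S'$ and gives a spectral sequence
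\[\bigoplus_\mu\Tor^{\widetilde E}_*(S,N_\mu^+)\ot\Tor^{\widetilde E}_*(N^-_\mu,S')\ \Longrightarrow\ \Tor^{\widetilde E}_*(S,S').\]
It converges because, with minimal resolutions, the complex is finite dimensional in each degree of the grading inherited from $\ext^*$. Thus $\Tor_i^{\widetilde E}(S,S')=0$ for $i>2\ell$, as required.

\emph{Vanishing in odd degrees.} We use an argument of Lenzing \cite{Le}. Let $a\in A$ be homogeneous of odd degree, so that $a^2=0$. Regard $a$ as an element of $E$ through the summand $\one$ of $L$. By the first two steps, the right modules $aE$ and $E/aE$ have finite resolutions by finitely generated projectives. Left multiplication by $a$ is zero on both. The Hattori--Stallings trace, with values in $E/[E,E]$, is additive in short exact sequences of such modules. So $a\in[E,E]$.

Taking homogeneous components, $a$ is a sum of commutators $fg-gf$ with $f$ of even degree and $g$ of odd degree. The map $\tr\colon E\to A$ vanishes on these. Therefore $a=\tr(a)=0$.
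\end{proof}

\section{Finite dimensional pointed Hopf algebras}\label{pointed}

Degenerations of the following kind were studied by Meir \cite{Me}, who related generation in degree one to the rigidity of Nichols algebras.

\begin{lemma}\label{degenerate}
A finite dimensional connected graded Hopf algebra $S$ in $\cD$ becomes a Nichols algebra after passing finitely many times to the associated graded of a finite Hopf algebra filtration in $\cD$.
\end{lemma}

\begin{proof}
The filtration by powers of $S^+$ and the coradical filtration both give connected graded Hopf algebras. Their components of degree one are $S^+/(S^+)^2$ and the space of primitive elements of $S$. Each contains a copy of $S_1$, and if $S$ is not a Nichols algebra, one of them is larger than $S_1$. The dimension of the degree one component can increase only finitely often.
\end{proof}

\begin{thm}\label{main}
Let $H$ be a finite dimensional Hopf algebra over a field $k$ of characteristic $0$. Assume that $H$ is pointed, or more generally that the coradical of $H$ or of $H^*$ is a subalgebra. Then $H$ and $D(H)$ have finitely generated cohomology, and $\coh^i(D(H),k)=0$ for all odd $i$.
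\end{thm}

\begin{proof}
In characteristic $0$, radicals and coradicals commute with field extension, as does cohomology. Finite generation of cohomology need only be tested on the quotient by the radical. So the hypothesis and conclusion are unaffected by extension and descent of scalars. As $H$ is defined over a finitely generated field, we may assume that $k=\C$.

The doubles of $H$ and $H^*$ have equivalent module categories, with corresponding trivial modules. To prove (E) we may therefore assume that the coradical $K$ of $H$ is a subalgebra. It is then a Hopf subalgebra, and is semisimple by the Larson--Radford theorem. The coradical filtration gives $\gr H=S\#K$ for a connected graded Hopf algebra $S$ in $\cD$. A Hopf algebra filtration of $S$ induces one of $S\#K$, with associated graded $(\gr S)\#K$. By Lemma \ref{degenerate}, finitely many degenerations lead from $H$ to some $\mathcal B(V)\#K$. This has property (E), by Theorem \ref{graded} if $V\ne0$ and by semisimplicity of $D(K)$ if $V=0$. Lemma \ref{deform} gives (E) for $H$.

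Finally, $D(H)$ is free over $H$, so
\[\coh^*(H,M)\simeq\coh^*(D(H),\Hom_H(D(H),M)).\]
This is finitely generated over $\coh^*(D(H),k)$, acting through restriction. Taking $M=k$, and then any finite dimensional $M$, proves the statement for $H$.
\end{proof}

As in \cite{MPSW}, applying the theorem to the adjoint module gives the following.

\begin{cor}
For $H$ as in Theorem \ref{main}, the Hochschild cohomology ring $\operatorname{HH}^*(H)$ is finitely generated.
\end{cor}

\begin{cor}\label{AS}
Let $H$ be a finite dimensional Hopf algebra in characteristic $0$ whose coradical $K$ is a subalgebra. Then $\gr H$ is the bosonization of a Nichols algebra over $K$. In particular, if $H$ is pointed, it is generated by grouplike and skew-primitive elements.
\end{cor}

\begin{proof}
Again assume $k=\C$. Write $\gr H=S\#K$. The primitive elements of $S$ are exactly $S_1$, and we must show that they generate. We may suppose that $S\ne\C$. Let $R=\mathcal B(V)$ be obtained from $S$ by Lemma \ref{degenerate}.

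By Theorem \ref{graded}, $A^3=0$. Lemma \ref{KL}, applied to shifts of $\one$, and \eqref{adj} show that $h^p(\one)$ and $h_q(\one)$ have no common simple summand in $\cD$ when $p+q=3$. Now $h^1(\one)=h_1(\one)=V$. So $V$ has no simple summand in common with $\Tor_2^R(\C,\C)$ or $\Cotor^2_R(\C,\C)$.

Go back through the degenerations from $R$ to $S$. At each step there is a spectral sequence in $\cD$ from $\Tor$ of the graded algebra to $\Tor$ of the filtered one. It replaces $\Tor_2$ by a subquotient, and by induction it has no nonzero differential from $\Tor_2$ to $\Tor_1$. None reaches $\Tor_0$, because the algebras are augmented. Hence $\Tor_1$ does not change, and likewise $\Cotor^1$ does not change. Thus $S^+/(S^+)^2\simeq V\simeq S_1$. The injection $S_1\to S^+/(S^+)^2$ is therefore bijective, and $S_1$ generates $S$.
\end{proof}

\begin{cor}\label{largep}
For every $n$ there is $p_0$ such that each pointed Hopf algebra of dimension $n$ over a field of characteristic $p>p_0$ has finitely generated cohomology.
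\end{cor}

\begin{proof}
For a nonzero class $\zeta$ of positive degree, let $C_\zeta$ be Carlson's module, the kernel of a representing map from a syzygy of $k$ to $k$. By the long exact sequences for multiplication by $\zeta$ and the graded Nakayama lemma, $H$ has finitely generated cohomology if and only if some product $C_{\zeta_1}\ot\dots\ot C_{\zeta_s}$, $s\geq0$, is projective. Once $s$ and the degrees are fixed, this is a first order condition on the structure constants of $H$. So is being pointed. An ultraproduct of counterexamples with characteristics tending to infinity would contradict Theorem \ref{main}.
\end{proof}

We end with a small example showing why the proof passes through the double.

\begin{example}
Let $R=\C[x]/(x^\ell)$ with $\ell>2$, and let $K=\C[\Z/\ell\Z]$, so that $R\#K$ is a Taft algebra. Then $h^*(\one)=\C[\zeta,\eta]/(\eta^2)$ with $\deg\eta=1$ and $\deg\zeta=2$. This algebra is not generated in degree one. The object $\nabla_\C$ has two composition factors, $\one$ and a simple object $L_\mu$ corresponding to a module of dimension $\ell-1$. The composition factors of $\nabla_\mu$ are the same, in the opposite order. Let $y\in\Ext^1(L_\mu,\one)$ and $y'\in\Ext^1(\one,L_\mu)$ be the two extension classes. By Theorem \ref{linear}, up to nonzero scalars,
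\[\zeta^i=(yy')^i\pi_\C,\qquad\zeta^i\eta=(yy')^iy\,\pi_\mu .\]
So $\zeta$ comes from the class $yy'\in A^2$, a product of degree one classes through a simple module of the double.
\end{example}

\begin{thebibliography}{MPSW}

\bibitem[ADL]{ADL} I. \'Agoston, V. Dlab and E. Luk\'acs, \emph{Quasi-hereditary extension algebras}, Algebr. Represent. Theory 6 (2003).

\bibitem[AAPW]{AAPW} N. Andruskiewitsch, I. Angiono, J. Pevtsova and S. Witherspoon, \emph{Cohomology rings of finite-dimensional pointed Hopf algebras over abelian groups}, Res. Math. Sci. 9 (2022); arXiv:2004.07149.

\bibitem[AG]{AG} N. Andruskiewitsch and M. Gra\~na, \emph{Braided Hopf algebras over non abelian finite groups}, Bol. Acad. Nac. Cienc. (C\'ordoba) 63 (1999).

\bibitem[AN]{AN} N. Andruskiewitsch and S. Natale, \emph{On the finite generation of the cohomology of abelian extensions of Hopf algebras}, Doc. Math.; arXiv:2407.05881.

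\bibitem[AS]{AS} N. Andruskiewitsch and H.-J. Schneider, \emph{Pointed Hopf algebras}, in New directions in Hopf algebras, MSRI Publ. 43, 2002.

\bibitem[An]{An} I. Angiono, \emph{On Nichols algebras of diagonal type}, J. Reine Angew. Math. 683 (2013).

\bibitem[AnG]{AnG} I. Angiono and O. S. Guti\'errez, \emph{Pointed Hopf algebras over non-abelian groups with decomposable braidings, II}, arXiv:2612.06253.

\bibitem[BB]{BB} A. Beilinson and J. Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. 16 (1993).

\bibitem[Be]{Be} Yu. Bespalov, \emph{Crossed modules and quantum groups in braided categories}, Appl. Categ. Structures 5 (1997).

\bibitem[BD]{BD} Yu. Bespalov and B. Drabant, \emph{Hopf (bi-)modules and crossed modules in braided monoidal categories}, J. Pure Appl. Algebra 123 (1998).

\bibitem[BFS]{BFS} R. Bezrukavnikov, M. Finkelberg and V. Schechtman, \emph{Factorizable sheaves and quantum groups}, Lecture Notes in Math. 1691, 1998.

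\bibitem[CPS]{CPS} E. Cline, B. Parshall and L. Scott, \emph{Abstract Kazhdan--Lusztig theories}, Tohoku Math. J. 45 (1993).

\bibitem[DV]{DV} D. Davis and K. Vilonen, \emph{Mixed Hodge modules and real groups}, arXiv:2202.08797; see also Theorem 3.7 of their paper arXiv:2309.13215.

\bibitem[De]{De} P. Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2 (2002).

\bibitem[EO1]{EO} P. Etingof and V. Ostrik, \emph{Finite tensor categories}, Mosc. Math. J. 4 (2004).

\bibitem[EO2]{EO2} P. Etingof and V. Ostrik, \emph{On semisimplification of tensor categories}, in Representation theory and algebraic geometry, Birkh\"auser, 2022.

\bibitem[FS]{FS} E. Friedlander and A. Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. 127 (1997).

\bibitem[GK]{GK} V. Ginzburg and S. Kumar, \emph{Cohomology of quantum groups at roots of unity}, Duke Math. J. 69 (1993).

\bibitem[Go1]{Go1} P. Godfard, \emph{Hodge structures on conformal blocks}, arXiv:2406.07459, revised version.

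\bibitem[Go2]{Go2} P. Godfard, \emph{Semisimplicity of conformal blocks}, arXiv:2507.06318.

\bibitem[KS]{KS} M. Kapranov and V. Schechtman, \emph{Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. 16 (2020).

\bibitem[Le]{Le} H. Lenzing, \emph{Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. 108 (1969).

\bibitem[LL]{LL} B. Li and G. Liu, \emph{Cohomology of pointed finite tensor categories}, arXiv:2410.09549.

\bibitem[Ma]{Ma} Z. Y. Ma, \emph{Weight filtration of Hurwitz spaces and quantum shuffle algebras}, arXiv:2601.03871.

\bibitem[MPSW]{MPSW} M. Mastnak, J. Pevtsova, P. Schauenburg and S. Witherspoon, \emph{Cohomology of finite dimensional pointed Hopf algebras}, Proc. London Math. Soc. 100 (2010); arXiv:0902.0801.

\bibitem[Me]{Me} E. Meir, \emph{Geometric perspective on Nichols algebras}, J. Algebra 601 (2022).

\bibitem[Ne]{Ne} C. Negron, \emph{Finite generation of cohomology for Drinfeld doubles of finite group schemes}, Selecta Math. 27 (2021).

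\bibitem[Sa1]{Sa1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem[Sa2]{Sa2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[Sa3]{Sa3} M. Saito, \emph{Extension of mixed Hodge modules}, Compositio Math. 74 (1990).

\bibitem[SV]{SV} D. \c Stefan and C. Vay, \emph{The cohomology ring of the 12-dimensional Fomin--Kirillov algebra}, Adv. Math. 291 (2016).

\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983).

\end{thebibliography}

\end{document}
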